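\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\Qbar}{{\overline{\bbQ}}}
\newcommand{\Pbar}{{\overline{P}}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\fra}{{\mathfrak a}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frq}{{\mathfrak q}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\RR}{R}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}
\newcommand{\tensor}{\otimes}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
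\newtheorem{conj}{Conjecture}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{ack*}{Acknowledgments}
\begin{document}

\title[A Manin--Mumford theorem for cycles]{A Manin--Mumford Theorem for
Cycles over Fields of transcendence degree One}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 Let $S$ be a surface with $p_g\neq 0$ over a number field. The generic
 point of a curve on $S$ gives a cycle in the Albanese kernel over a
 field of transcendence degree one. Green, Griffiths and Paranjape found
 curves for which this cycle is non-zero. We show that the curves of a
 given degree for which it is zero have bounded height, and that their
 Zariski closure is a finite union of points and of special families
 governed by abelian varieties. In particular they are not Zariski dense
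 in any very ample linear system, and they are finite in number unless
 the transcendental cohomology of $S$ occurs in an abelian variety. No
 bound is imposed on the field of definition of the curves.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a smooth, geometrically connected surface in a projective
space over a number field $k\subset\Qbar\subset\bbC$. All Chow groups
have rational coefficients. For an extension $K$ of $k$, let
$F^2\CH^2(S\tensor K)$ be the kernel of the Albanese map on zero cycles
of degree zero.
\begin{conj}[Bloch--Beilinson]
 $F^2\CH^2(S\tensor\Qbar)=0$.
\end{conj}
Examples of Schoen and Nori \cite{Schoen} show that this fails over
fields of transcendence degree one. Green, Griffiths and Paranjape
\cite{GGP} proved that it fails over the algebraic closure of $k(t)$ for
every $S$ with $p_g(S)\neq0$; see also \cite{Saito}. {\em We assume from
now on that $p_g(S)\neq0$.}

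The cycles of \cite{GGP} come from curves on $S$. Let
$T\subset\HH^2(S(\bbC),\bbQ)$ be the orthogonal complement of the divisor
classes. After enlarging $k$, there is an idempotent correspondence
$\pi\in\CH^2(S\times S)$ which acts on cohomology as the orthogonal
projection to $T$, kills $\CH^1$, and projects $\CH^2$ onto $F^2\CH^2$
(see \cite{KMP}). We fix one. Let $C\subset S\tensor\Qbar$ be an integral
curve with generic point $\eta$, and let $x\in C(\Qbar)$. Put
\[ \xi_C=\pi_*(\eta-x)\in F^2\CH^2(S\tensor\Qbar(C)). \]
We call $C$ {\em exceptional} if $\xi_C=0$; by specialisation this does
not depend on $x$. Any curve which is not exceptional gives a non-zero
cycle over the algebraic closure of $k(t)$. The constant cycle curves of
Huybrechts \cite{Huy}, those on which all points are rationally
equivalent in $S$, are exceptional. On a regular surface the two notions
agree.

The proof in \cite{GGP} uses Hilbert irreducibility, following Terasoma
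\cite{Terasoma}. It shows that the exceptional {\em $k$-rational} members
of a pencil form a thin set. Kahn \cite{Kahn} used a theorem of Cadoret
and Tamagawa to replace ``thin'' by ``finite'' for Lefschetz pencils on
surfaces of motivated abelian type, and he did so even modulo algebraic
equivalence. Huybrechts \cite{Huy} showed that a linear system on a K3
surface contains finitely many constant cycle curves {\em of a given
order}. In this paper we treat all curves of a given degree together,
singular or not, and we bound neither the field of definition nor the
order. In Section~1 we prove the following.
\begin{propn}\label{MainProp}
 The exceptional curves of a given degree form a set of bounded height
 in the Hilbert scheme of $S$.
\end{propn}

This set can be infinite. On the Kummer surface of a product
$E_1\times E_2$ of elliptic curves, the image of $E_1\times\{y\}$ is a
constant cycle curve for each torsion point $y$ (see \cite{Huy}). We now
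describe the families which resemble this one.

By a {\em family} we mean a smooth connected quasi-projective variety
$P$, a smooth projective curve $\rho:\calC\to P$ and a morphism
$f:\calC\to S$ with the following properties. Each $f_s:C_s\to S$ is the
normalisation of an integral curve, this curve is not in the base locus
of $|K_S|$, and the resulting map from $P$ to the Hilbert scheme is
unramified. Every irreducible subvariety of the Hilbert scheme whose
general member is integral has a dense open subset which is a family. Let
$v$ be a tangent vector to $P$ at $s$ and $\omega\in\HH^0(S,K_S)$.
Contracting $f^*\omega$ with local lifts of $v$ gives a holomorphic
$1$-form $\iota_v\omega$ on $C_s$. Our conditions imply that
\begin{equation}\label{inj}
 v\mapsto(\omega\mapsto\iota_v\omega)\quad\text{is injective.}
\end{equation}
We call the family {\em abelian} if there is an \'etale morphism from
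$P\tensor\bbC$ to an abelian variety $A\neq0$ such that, for each
invariant vector field $v$ on $A$ and each $\omega$, the section
$s\mapsto[\iota_v\omega]\in\HH^1(C_s,\bbC)$ is flat for the Gauss--Manin
connection. An irreducible subvariety of the Hilbert scheme is called
abelian if it is dominated by an abelian family.

Section~2 contains a lower bound for Galois orbits and Section~3 the
Hodge theory of abelian families. In Section~4 we combine these with
Proposition~\ref{MainProp} to obtain our main result.
\begin{thm}\label{MainThm}
 Let $S$ be any surface with $p_g(S)\neq0$ over a number field, and let
 $\Xi$ be a set of exceptional curves of bounded degree on
 $S\tensor\Qbar$. Then each irreducible component of the Zariski closure
 of $\Xi$ in the Hilbert scheme is a point or is abelian.
\end{thm}
For the curves $C_1\times\{y\}$ on a product $C_1\times C_2$, this is the
Manin--Mumford conjecture for $C_2$, proved by Raynaud. Abelian families
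are rare, and the theorem has the following consequences.
\begin{cor}\label{Linear}
 Every very ample linear system on $S$ has a dense Zariski open subset
 $U$ such that $\xi_C\neq0$ for all $C\in U(\Qbar)$.
\end{cor}
\begin{cor}\label{Finite}
 Suppose that one of the following conditions holds:
 \begin{enumerate}
 \item The Hodge structure $T$ does not embed in $\HH^2$ of an abelian
   variety.
 \item $p_g(S)\geq2$ and, for some $l$, the Galois group of $k$ has open
   image in the orthogonal group of $T\tensor\bbQ_l(1)$.
 \end{enumerate}
 Then $\xi_C\neq0$ for all but finitely many integral curves
 $C\subset S\tensor\Qbar$ of each degree. In particular, there are only
 finitely many constant cycle curves of each degree.
\end{cor}
By the argument of \cite{Terasoma}, condition (2) holds for all surfaces
in $\bbP^3_k$ of a given degree $\geq5$ outside a thin set. We do not
treat surfaces which are not defined over a number field.

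\begin{ack*}
The proof follows the strategy of Pila and Zannier \cite{PZ}. It was
applied to families of abelian varieties by Masser and Zannier \cite{MZ}
and by Gao and Habegger \cite{GH}; the tori which occur here are not
algebraic in general. The height used in Section~1 was studied by Zhang
\cite{Zhang}. Proposition~\ref{MainProp} is modelled on Silverman's
specialisation theorem and on the work of Gao and Zhang \cite{GZ} on the
Gross--Schoen and Ceresa cycles. Kerr and Tayou \cite{KT} applied
functional transcendence to the torsion locus of the Ceresa cycle. The
use of determinants and weights in Section~2 goes back to Faltings.
\end{ack*}

\section{The Height of an Exceptional Curve}

Let $P$ be a family over $\Qbar$. We shall freely enlarge $k$ and replace
$P$ by a connected variety \'etale over it. Put
\[ Z=(f\times1)^*\pi\in\CH^2(\calC\times S). \]
Since $f_s^*T=0$, the restriction $Z_s$ of $Z$ to $X_s=C_s\times S$ is
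homologically trivial. The first lemma is essentially that of Green and
Griffiths in \cite{GGP}.
\begin{lemma}\label{Const}
 If $f(C_s)$ is exceptional, then $Z_s=C_s\times z$ in $\CH^2(X_s)$ for
 a zero cycle $z$ of degree zero on $S\tensor\Qbar$.
\end{lemma}
\begin{proof}
 Let $z=\pi_*x$. The class $Z_s-C_s\times z$ vanishes over the generic
 point of $C_s$, so it is a sum of classes $c\times D$ with $c\in C_s$
 and $D$ a divisor on $S$. Now apply $\pi$ to the second factor. This
 fixes $Z_s-C_s\times z$ and kills each $c\times D$.
\end{proof}

We recall the height pairing of Beilinson and Bloch
\cite{Beilinson,Bloch}. Let $Z_1$ and $Z_2$ be homologically trivial
$1$-cycles with disjoint supports on $X=C\times S$, over a number field.
In Betti or $l$-adic cohomology they cut out a subquotient $B$ of
$\HH^3(X-|Z_1|,|Z_2|)(2)$. From bottom to top, its graded pieces are
\[ \bbQ_l(1),\qquad H=\HH^3(X)(2),\qquad \bbQ_l. \]
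At a finite place $v$ we take $l=2$, or $l=3$ if $v\mid2$. The
weight-monodromy conjecture holds for curves and surfaces
\cite{RZ,deJong}, hence for $H$. So the local Galois cohomology of $H$
vanishes, and $H$ is a direct summand of $B$ at $v$. Let $N$ be the
logarithm of the monodromy at $v$. It follows that $1\in\bbQ_l$ has a
lift $b\in B$ with $Nb$ in the bottom piece, and that $Nb$ does not depend
on such a lift. This number is the local index
$\langle Z_1,Z_2\rangle_v$. We regard it as a complex number by fixing an
embedding $\bbQ_l\subset\bbC$. At an infinite place the local index is
$\frac12\int_{Z_2}g$, where $dd^cg+\delta_{Z_1}=0$.

The local indices satisfy the projection formula. Their sum
$\langle Z_1,Z_2\rangle$, normalised like the absolute Weil height,
depends only on the rational equivalence classes. As $C_s\times z$ has
zero direct image in $S$, Lemma~\ref{Const} gives
\begin{equation}\label{zero}
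 \langle Z_s,Z_s\rangle=0\quad\text{if $f(C_s)$ is exceptional.}
\end{equation}

We compare this height with a Weil height. Let $\dim P>0$. By stable
reduction for maps, we may assume that $P=\Pbar-D$ with $\Pbar$ smooth
and projective and $D$ a strict normal crossing divisor, and that $\calC$
extends to a nodal curve over $\Pbar$ to which $f$ extends. For $x\in S$,
let $\calD_x$ be the restriction to $\Pbar\times\{x\}$ of the divisor
$(\rho,f)_*\calC$ on $\Pbar\times S$. The $\calD_x$ are algebraically
equivalent. Their sum over a linear section of $S$ of codimension two is
the pull-back of a hyperplane section of the Chow variety. Hence they are
big.

Choose cycles $\pi_1$ and $\pi_2$ representing $\pi$, in general position
with respect to each other and to $\{x\}\times S$ for the finitely many
base points $x$ of the family. After shrinking $P$, they pull back to
disjoint cycles $Z_{1,s}$ and $Z_{2,s}$ on each $X_s$, and the spaces $B$
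form a local system on $P$ which is lisse on a model over an open subset
of $\operatorname{Spec}\calO_k$. After a finite \'etale cover, we may
assume for $l=2,3$ that the arithmetic fundamental group of $P$ acts on
$B$, $\HH^*(C_s)$ and $\HH^*(S)$ by matrices congruent to $1$ modulo
$l^2$. We adjust $\Pbar$ accordingly. The zero cycle
$\zeta=\pr_{1*}(\pi_1\cdot\pi_2)=\sum n_xx$ has degree $\dim T>0$. So
\[ \calD=\sum n_x\calD_x \]
is a big $\bbQ$-divisor, supported on $D$. Let $\mu_i$ be its
multiplicity along the component $D_i$ of $D$. Let $\epsilon$ be the
endomorphism of $B$ which maps the top piece identically to the bottom
one, Tate twists being ignored.
\begin{lemma}\label{Top}
 Let $o\in\Pbar(\bbC)$, and let $N_i$ be the logarithms of the local
 monodromies of $B$ around the $D_i$ through $o$. There are a lift
 $b\in B$ of $1$ and a linear form $b^*$ on $B$, equal to the identity on
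 the bottom piece, such that
 \[ (N_i-\mu_i\epsilon)b=0,\qquad b^*(N_i-\mu_i\epsilon)=0
    \qquad\text{for all $i$.} \]
\end{lemma}
\begin{proof}
 Over a small polydisc $\Delta$ around $o$, the curve $\calC_\Delta$
 retracts onto $C_o$. Each component of $C_o$ maps to an algebraic cycle
 on $S$, so $f^*T=0$ in $\HH^2(\calC_\Delta)$. Thus the pull-back $Z_1$
 of $\pi_1$ has zero class in $\HH^4(\calC_\Delta\times S)$, and its
 class with supports is the boundary of a class on the complement of the
 inverse image of $|\pi_1|$. This gives a lift of $1$ to
 $B/\bbQ(1)$ which is killed by all $N_i$. Let $b$ lift it to $B$. Then
 $N_ib$ is the local index of $Z_1$ and $Z_2$ over a disc transverse to
 $D_i$. As the two cycles have zero class on the special fibre over this
 disc, the index is their intersection number on a resolution of the
 total space \cite[\S2]{Beilinson}. By the projection formula this is
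 $\mu_i$. Exchanging $Z_1$ and $Z_2$ replaces $B$ by its dual and gives
 $b^*$.
\end{proof}
The same proof applies after pull-back to an alteration of $\Pbar$. We
also need a known fact about weighted least squares.
\begin{lemma}\label{Matrix}
 Let $\delta_1,\dots,\delta_m$ span $\bbR^n$ and put
 $M=\sum y_j\delta_j\delta_j^t$. Then the vectors $M^{-1}y_j\delta_j$ are
 bounded for $y\in\bbR_{>0}^m$.
\end{lemma}
\begin{proof}
 By the Cauchy--Binet formula, $\det M=\sum_{|I|=n}\det(\delta_I)^2y^I$.
 By the same formula, the numerators in Cramer's rule are fixed linear
 combinations of the monomials $y^I$ with $\det(\delta_I)\neq0$.
\end{proof}
\begin{lemma}\label{FinitePl}
 Let $\lambda_v$ be the Weil functions of $\calD$ at the finite places,
 given by an integral model. Then
 $\langle Z_{1,s},Z_{2,s}\rangle_v-\lambda_v(s)$ is bounded on
 $P(\overline{k}_v)$ for each $v$, and is zero for almost all $v$.
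\end{lemma}
\begin{proof}
 By \cite{deJong}, after a finite extension of $k_v$ and an alteration,
 $\Pbar$ has a regular projective model $\calP$ over which $\calC|_P$
 extends to a semistable curve, and such that the special fibre is
 reduced and forms with the closure of $D$ a strictly semistable pair. We
 use the index $i$ for horizontal components of the boundary and $j$ for
 components of the special fibre. Our local systems have pro-$l$
 monodromy, so they are tame along the boundary.

 Let $s\in P(\overline{k}_v)$. Let $x_i$ and $x_j$ be the valuations at
 $s$ of local equations of the boundary components through its reduction.
 We normalise the valuation, and with it the local index, so that
 $\sum x_j=1$. The logarithm of the monodromy at $s$ is
 \[ N=\sum_ix_iN_i+\sum_jx_jN_j, \]
 and we may take $\lambda_v(s)=\sum\mu_ix_i$. The commuting operators
 $N_i$, $N_j$, and the further data used below, are constant up to
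 isomorphism along the strata of a finite stratification of the special
 fibre. So we regard them as fixed, and seek a bound independent of $x$.
 The horizontal components through a point of $\calP$ also meet in
 characteristic zero in every \'etale neighbourhood of that point. Hence
 Lemma~\ref{Top} provides $b$ and $b^*$. Choose a linear lift of $H$ to
 $B$. If $w\in H$ is such that $N(b-w)$ is in the bottom piece, then
 \begin{equation}\label{index}
  \langle Z_{1,s},Z_{2,s}\rangle_v=b^*N(b-w)
    =\sum_i\mu_ix_i+\sum_jx_j\,b^*N_j(b-w).
 \end{equation}
 For almost all $v$ we can take for $\calP$ a smooth model of $\Pbar$,
 with $B$ unramified along the special fibre. The last sum is then zero.

 In general we have to choose $w$ with care. On
 $H\subset\HH^*(C)\tensor\HH^*(S)$ we have $N_i=M_i$ and $N_j=M_j+N_S$,
 where $N_S$ is the monodromy of $S$ at $v$ and $M_i$, $M_j$ act on the
 first factor. Thus $N=M+N_S$ with $M=\sum x_iM_i+\sum x_jM_j$. By the
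 Picard--Lefschetz formula, each $M_i$ and $M_j$ is (up to a common sign)
 a non-negative integral combination of the operators
 $\langle\,\cdot\,,\delta\rangle\delta$, where $\delta$ runs over the
 vanishing cycles. These lie in the rational cohomology of the dual
 graph, which is isotropic. So $M^2=0$, and the kernel of $M$ on
 $\HH^1(C)$ is independent of $x$. Fix a complement $V$ to this kernel.

 Each component of the special fibre contains the reduction of a point of
 $P$ which meets no other boundary component. The local Galois cohomology
 of $H$ vanishes at such a point. Hence there are fixed $w_j\in H$ with
 $N_jb=N_jw_j$ in $H$. Put $\bar w=\sum x_jw_j$, a bounded vector. In $H$
 we then have
 \[ N(b-\bar w)=\sum_jx_jM_jw_j-M\bar w=My, \]
 where $y\in V\tensor\HH^2(S)$ is bounded by Lemma~\ref{Matrix}. Since
 some $w$ exists, $My=Nw'$ for some $w'\in H$. Write $w'=w'_0+w'_1$ with
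 $w'_0\in V\tensor\HH^2(S)$ and $Mw'_1=0$. Then $N_Sw'_0=0$ and
 $M(y-w'_0)=N_Sw'_1$. Therefore $y\in V\tensor(\ker N_S+\im N_S)$. We can
 thus write $y=y'+N_Sy''$, with $y'$ and $y''$ bounded and $N_Sy'=0$. As
 $N(y'+My'')=My$, we may take
 \[ w=\bar w+y'+\sum_jx_jM_jy''+\sum_ix_iM_iy''. \]
 Only the last sum can be unbounded. It does not contribute to
 \eqref{index}, because
 $b^*N_j(N_i-\mu_i\epsilon)=b^*(N_i-\mu_i\epsilon)N_j=0$.
\end{proof}
\begin{lemma}\label{InfinitePl}
 At an infinite place $v$, the index
 $\langle Z_{1,s},Z_{2,s}\rangle_v$ differs from a Weil function of
 $\calD$ by a bounded function on $P(\bbC)$.
\end{lemma}
\begin{proof}
 Let $\phi_1,\phi_2,\dots$ be real harmonic forms on $S$ which give a
 basis of $T^{1,1}$ with $\int\phi_i\wedge\phi_j=-\delta_{ij}$. Choose
 Green forms $g_1$ and $g_2$ for $\pi_1$ and $\pi_2$ with harmonic
 curvature. This curvature pulls back to
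 $-\sum f_s^*\phi_i\boxtimes\phi_i$ on $X_s$. Write
 $f_s^*\phi_i=dd^cu_i$. Then $g=(f_s\times1)^*g_1+\sum u_i\phi_i$
 satisfies $dd^cg+\delta_{Z_{1,s}}=0$. The class $\pr_{1*}(g_1*g_2)$ is
 represented by $\sum n_xG_x$, where $G_x$ is a Green form for the point
 $x$. By Stokes' theorem and the functoriality of the $*$-product
 \cite{GS},
 \[ 2\langle Z_{1,s},Z_{2,s}\rangle_v=\sum_xn_x\int_{C_s}f_s^*G_x
      -\sum_i\int_{C_s}du_i\wedge d^cu_i. \]
 Fix a smooth metric on the line bundle of the divisor $(\rho,f)_*\calC$.
 On $\{s\}\times S$ it gives a Green function $\gamma_s$ for $f(C_s)$,
 with curvature $c_s$. Let $\omega_x$ be the curvature of $G_x$. The
 commutativity of the $*$-product gives
 \[ \int_{C_s}f_s^*G_x=\gamma_s(x)+\int_Sc_s\wedge G_x
      -\int_S\gamma_s\,\omega_x. \]
 The last two terms are continuous on $\Pbar(\bbC)$, and
 $\frac12\gamma_s(x)$ is a Weil function of $\calD_x$.

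 It remains to bound the $L^2$-norm of $du_i$ for $s$ near any
 $o\in\Pbar(\bbC)$. The form $\phi_i$ has integral zero on each component
 of $f(C_o)$. So $\phi_i=d\beta$ on a neighbourhood of $f(C_o)$, and we
 may take $\beta$ bounded. Integration by parts gives
 $\|du_i\|^2\ll\|du_i\|\,\|f_s^*\beta\|$. Finally $\|f_s^*\beta\|^2$ is
 at most $\sup|\beta|^2$ times the area of $f(C_s)$, which is constant.
\end{proof}
Summing over all places, we obtain
\[ \langle Z_s,Z_s\rangle=h_{\calD}(s)+O(1)\qquad(s\in P(\Qbar)). \]
Since $\calD$ is big, $h_\calD$ dominates a positive multiple of an ample
height, up to a constant, on a dense open subset of $P$. By \eqref{zero},
the exceptional curves in this subset have bounded height. The integral
curves of a given degree lie in finitely many components of the Hilbert
scheme, so Proposition~\ref{MainProp} follows by noetherian induction.

\section{Galois Orbits}

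Write $G_K$ for the absolute Galois group of a field $K$. Let $\Lambda$
be the $G_k$-module $\HH^2(S\tensor\Qbar,\widehat{\bbZ}(1))$ modulo
torsion. It has weight zero, while the Tate module of an abelian variety
has weight $-1$. We need a quantitative form of this difference.
\begin{propn}\label{Galois}
 Let $A$ be a principally polarised abelian variety of dimension $g$ and
 stable Faltings height at most $h$, over an extension $K$ of $k$ of
 degree $d$. Let $u:\Lambda\to A(\Qbar)$ be a $G_K$-equivariant
 homomorphism of finite order. Then the order of $u$ is at most
 $(2d)^\kappa$, where $\kappa$ depends only on $S$, $k$, $g$ and $h$.
\end{propn}
\begin{proof}
 Call a quantity {\em bounded} if it is bounded in terms of $S$, $k$, $g$
 and $h$, and {\em small} if it is at most a bounded power of $2d$. We may
 replace $K$ by extensions of bounded degree, and so assume that all
 endomorphisms of $A$ are defined over $K$. We use two theorems of Masser
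 and W\"ustholz. First, $K$-isogenous abelian varieties are linked, in
 both directions, by $K$-isogenies of degree polynomial in $d$ and in the
 height of either one (see \cite{GR} for this form). Second, the
 discriminant of $\End A$ is small \cite{MW}. Hence so is the product
 $\delta$ of the primes above which some simple factor of
 $\End(A)\tensor\bbQ$ ramifies over its centre.

 There is an isogeny of small degree from $A$ to a product of simple
 abelian varieties whose endomorphism rings are maximal orders. These
 have height $O(\log 2d)$, and it suffices to treat each of them. So we
 forget the polarisation and assume that $A$ is simple and that
 $\calR=\End A$ is a maximal order. Its centre is the ring of integers
 $\calO$ of a totally real or CM field $L$. The adelic Tate module
 $\Theta$ of $A$ is free over $\widehat{\calO}$, say of rank $m$. Let
 $\psi:G_K\to\widehat{\calO}^\times$ be its determinant, and let $n$ be
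 the number of roots of unity in $L$.

 We first replace $u$ by an eigenvector. Let $M=u(\Lambda)$. Composing
 $A\to A/M$ with an isogeny $A/M\to A$ of small degree $c$, we obtain
 $\phi\in\calR$ with $c\ker\phi\subset M\subset\ker\phi$. We have
 $\calR\ker\phi=J\Theta/\Theta$, where $J=\calR\phi^{-1}\calR$. By the
 structure of two-sided ideals in a maximal order, there is an ideal
 $\fra_0\subset\calO$ with
 $\fra_0^{-1}\calR\subset J\subset(\delta\fra_0)^{-1}\calR$. Define
 $\fra$ by $\fra^{-1}=\calO+c\fra_0^{-1}$. Then $c\delta\fra$ kills $M$,
 so it is enough to show that $\Nm\fra$ is small. Write
 $\calR M=\Theta'/\Theta$. As $\Theta'\supset\fra^{-1}\Theta$, the module
 $\Theta'/\fra\Theta'$ is a quotient of $\calR\tensor\Lambda$. Taking the
 $n$-th power of its determinant, we get a surjection
 \[ x:\Lambda_1=(\calR\tensor\Lambda)^{\tensor mn}\to\calO/\fra,
    \qquad x\circ\sigma=\psi(\sigma)^nx\quad(\sigma\in G_K). \]
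 Here $\Lambda_1$ is a $G_k$-module of weight zero and of bounded rank
 $r$.

 The components of $\psi$ form an $L$-rational compatible system
 \cite{Ribet}, so they come from an algebraic Hecke character
 \cite{Henniart}. Enlarge $K$ to contain the compositum $K_1$ of $k$ and
 the Galois closure of $L$; this field has bounded degree. The infinity
 type is then $\mu\circ\Nm_{K/K_1}$ for a homomorphism of tori
 $\mu:K_1^\times\to L^\times$. By the Weil bounds, $\psi\bar\psi$ is the
 $m$-th power of the cyclotomic character. The values of $\psi$ at
 Frobenius elements are integral, so the exponents of $\mu$ lie between
 $0$ and $m$. Moreover $\mu$ maps units to roots of unity. By class field
 theory, with the appropriate normalisation of the Artin map,
 \begin{equation}\label{Hecke}
  \psi(\sigma)\mu(y)\in L^\times
 \end{equation}
 whenever $\sigma\in G_K$ and $y$ is a finite id\`ele of $K_1$ with the
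 same image as $\sigma$ in $G_{K_1}^{\rm ab}$.

 Consider the primes $p\nmid\Nm\fra$ above which $S$ has good reduction.
 For each one choose a prime $\frp\mid p$ of $K_1$ and a Frobenius element
 $\varphi_p\in G_{K_1}$ at $\frp$. Its image in $G_{K_1}^{\rm ab}$ is that
 of a uniformiser $y_p$ at $\frp$. The tuple of cosets
 $(G_K\varphi_p^j)_{1\leq j\leq r}$ takes at most $d^r$ values. So there
 are two such primes
 \[ p\neq q,\qquad p,q\leq(2d+\log\Nm\fra)^{O(1)}, \]
 for which $\sigma_j=\varphi_p^j\varphi_q^{-j}$ lies in $G_K$ for
 $0\leq j\leq r$. By \eqref{Hecke},
 $\gamma_j=\psi(\sigma_j)\mu(y_p/y_q)^j$ lies in $L^\times$. It generates
 the ideal $\mu(\frp/\frq)^j$ and agrees with $\psi(\sigma_j)$ away from
 $pq$. In particular $\gamma_j\bar\gamma_j=(\Nm\frp/\Nm\frq)^{mj}$. It
 follows that $\gamma_j/\gamma_1^j$ is a root of unity. With
 $\gamma=\gamma_1^n$ we obtain
 \[ x\circ\varphi_p^j=\gamma^j\,x\circ\varphi_q^j
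    \qquad(0\leq j\leq r). \]

 Let $P_p$ and $P_q$ be the characteristic polynomials of $\varphi_p$ and
 $\varphi_q$ on the prime-to-$pq$ part of $\Lambda_1$. By Deligne's
 theorem they have rational coefficients, with denominators dividing a
 bounded power of $pq$, and their roots have absolute value $1$. Extend
 $x$ linearly to $\Lambda_1\tensor\calO/\fra$. Then
 \[ x\circ P_p(\gamma\varphi_q)=x\circ P_p(\varphi_p)=0,\qquad
    x\circ P_q(\varphi_q)=0. \]
 As $x$ is surjective, the resultant of $P_p(\gamma X)$ and $P_q(X)$ is
 zero modulo $\fra$. This resultant is a non-zero element of $L$, because
 $|\gamma|\neq1$. After multiplication by a bounded power of $pq$, it is
 an algebraic integer whose conjugates are at most $(pq)^{O(1)}$. Hence
 $\Nm\fra\leq(2d+\log\Nm\fra)^{O(1)}$, and $\Nm\fra$ is small.
\end{proof}

\section{Abelian Families}

Let $P$ be a family over $\bbC$. Fix a positive integer which clears the
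denominators of $\pi$. The Abel--Jacobi invariant of the corresponding
multiple of $Z$ has a K\"unneth component which is an extension of
admissible variations of mixed Hodge structure
\[ 0\to W\to E\to\bbZ\to0,\qquad
   W_s=\HH^1(C_s,\bbZ(1))\tensor\HH^2(S,\bbZ(1))/\text{torsion}. \]
The fibre $E_s$ is a subquotient of $\HH^3(X_s-|Z_s|)$; we shrink $P$ so
that these groups form a local system. If $P$ is defined over $k$, then
$E\tensor\bbZ_l$ comes from a lisse sheaf on $P$ over $k$.

As $W$ has weight $-1$, there is a unique lift
$e(s)\in E_{s,\bbR}\cap F^0$ of $1$. By parallel transport we regard $e$
as a real analytic map from the universal cover of $P$ to an affine space
under $W_\bbR$. The projection
\[ \theta:W_\bbC\to\HH^1(C_s,\bbC)\tensor\HH^{0,2}(S)
     =\Hom(\HH^0(S,K_S),\HH^1(C_s,\bbC)) \]
kills $F^0$. It is flat, because $S$ does not vary. The component of the
class of $Z$ in $\HH^0(\calC,\Omega^2)\tensor\HH^{0,2}(S)$ is $f^*$. So
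the usual description of the infinitesimal invariant
\cite[Ch.~7]{Voisin} gives, up to a non-zero constant,
\begin{equation}\label{deriv}
 \theta(de(v))(\omega)=[\iota_v\omega].
\end{equation}
By \eqref{inj}, the map $e$ is an immersion.

Let $G$ be the identity component of the Zariski closure of the monodromy
group of $E_\bbQ$. The subgroup acting trivially on $W$ is a vector space
$U(P)\subset W_\bbQ$, and it is a sub-variation of Hodge structure by
\cite{Andre}. The quotient $G/U(P)$ is reductive, so $1$ has an invariant
lift to $E_\bbQ/U(P)$. By the theorem of the fixed part \cite{SZ}, $e$ is
constant modulo $U(P)_\bbR$. Conversely, the affine span of the image of
$e$ is stable under monodromy, hence under translation by $U(P)$. Thus
{\em $U(P)_\bbR$ is the direction of the affine span of the image of
$e$}. In particular $\dim U(P)\geq2\dim P$. We call $P$ {\em linear} if
equality holds. This is unaffected by replacing $P$ by a variety \'etale
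over it.
\begin{lemma}\label{LinAb}
 Let $P$ be linear and of positive dimension. Then $U=U(P)$ has Hodge
 types $(-1,0)$ and $(0,-1)$, and $F^0U=U_\bbC\cap\ker\theta$. A finite
 \'etale cover of $P$ is an abelian family.
\end{lemma}
\begin{proof}
 The map $de$ identifies the tangent space at $s$ with
 $U_\bbR=U_\bbC/F^0$. By \eqref{inj} and \eqref{deriv}, $\theta$ embeds
 this space in $\HH^{1,0}(C_s)\tensor\HH^{0,2}(S)$. This gives the first
 assertions. So the Hodge decomposition of $U$ is flat, and its monodromy
 is unitary and integral, hence finite. Pass to a finite \'etale cover on
 which $U$ is constant. Let $U^\perp$ be its complement for the natural
 polarisation of $W$. The extension $E_\bbQ/U^\perp$, with the lattice
 given by the image of $E$, defines a holomorphic map
 \[ a:P\to A=U_\bbC/(F^0+U_\bbZ) \]
 to an abelian variety. By admissibility it extends to a smooth
 compactification of $P$, so it is algebraic. Its derivative is $de$, so
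 it is \'etale. An invariant vector field on $A$ is a constant vector
 $v\in U_\bbR$, and $\theta(v)$ is flat. Now use \eqref{deriv}.
\end{proof}

We shall use the Ax--Schanuel theorem of Gao and Klingler \cite{GK} and
of Chiu \cite{Chiu} in the following form. Consider an admissible
graded-polarised integral variation on a smooth connected variety $Q$,
with connected algebraic monodromy group $G$. Let $\check D$ be the
$G(\bbC)$-orbit which contains its Hodge filtrations. Let $Y\subset Q$ be
a Zariski dense irreducible analytic germ, and suppose that a local
period map sends $Y$ into an algebraic subvariety $\Sigma$ of $\check D$.
Then
\[ \dim\check D-\dim\Sigma\leq\dim Q-\dim Y. \]
\begin{lemma}\label{Arc}
 Let $s(t)$ be a non-constant real analytic arc in $P(\bbC)$ such that the
 arc $e(s(t))$ is semi-algebraic. Then the smooth locus $Q$ of its Zariski
 closure is a linear family.
\end{lemma}
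\begin{proof}
 Complexify $t$ near a point where $s(t)\in Q$. This gives a germ of
 complex curve $Y$ which is Zariski dense in $Q$. The function $e(s(t))$
 extends holomorphically. Its extension takes values in a complex
 algebraic curve $\Gamma$ of lifts of $1$, and still lies in
 $F^0E_{s(t)}$.

 Let $\check D$ be the orbit attached to $E|_Q$, and $\check D_0$ the
 orbit attached to $W|_Q$. The fibres of $\check D\to\check D_0$ contain
 the orbits of $U(Q)_\bbC$, so they have dimension at least
 $\frac12\dim U(Q)$. A point of $\check D$ is determined by its image in
 $\check D_0$ and by one lift of $1$ in $F^0$. Hence the points for which
 $F^0$ meets $\Gamma$ form a constructible set of dimension at most
 $\dim\check D_0+1$. This set contains the image of $Y$. The theorem just
 quoted gives $\frac12\dim U(Q)-1\leq\dim Q-1$.
\end{proof}

\section{The General Case}

Let $P$ be a family over $k$. We call $s\in P(\Qbar)$ {\em split} if
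$e(s)$ is rational and, for each $l$, its image in $E_s\tensor\bbQ_l$ is
fixed by an open subgroup of $G_{k(s)}$. It is then fixed by all of
$G_{k(s)}$. Indeed, by weights, no non-zero vector of $W_s\tensor\bbQ_l$
has an open stabiliser.
\begin{lemma}\label{Split}
 If $f(C_s)$ is exceptional, then $s$ is split. On a set of split points
 of bounded height, the denominator of $e(s)$ is at most
 $(2[k(s):k])^\kappa$ for some constant $\kappa$.
\end{lemma}
\begin{proof}
 Let $z$ be as in Lemma~\ref{Const}. Since $\HH^2(S-|z|)=\HH^2(S)$, the
 extension $E_s$ can be computed on $C_s\times(S-|z|)$. There $Z_s$ is
 rationally equivalent to zero. A rational equivalence has compatible
 Betti and $l$-adic classes in $\HH^3$ of the complement of $|Z_s|$. They
 give a rational lift of $1$ which lies in $F^0$ and is fixed by the
 Galois group of a field of definition. So $s$ is split.

 For a split point $s$, the class of $e(s)$ modulo $E_s$ is a
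 $G_{k(s)}$-invariant element of
 $W_s\tensor\bbQ/\bbZ=\Hom(\Lambda,J(C_s)_{\rm tors})$. If $s$ has bounded
 height, then $J(C_s)$ has bounded Faltings height, and
 Proposition~\ref{Galois} applies.
\end{proof}

Let $\Xi\subset P(\Qbar)$ be a $G_k$-stable, Zariski dense set of split
points of bounded height. We are going to show that $P$ is linear.
\begin{lemma}\label{Count}
 If $\dim P>0$, then $P\tensor\bbC$ contains a linear family $Q$ of
 positive dimension which lies in no proper closed subvariety of $P$
 defined over $\Qbar$.
\end{lemma}
\begin{proof}
 Definability refers to the o-minimal structure $\bbR_{\rm an,exp}$. By
 the definability of mixed period maps \cite{BBKT}, $P(\bbC)$ is a finite
 union of definable sets $\Omega$ on each of which a branch of $e$ is
 definable and bounded. Since $e$ is locally injective, we may subdivide
 so that $e:\Omega\to e(\Omega)$ is a homeomorphism.

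 We apply the Pila--Wilkie theorem, in the form
 \cite[Theorem~3.6]{Pila}, to the sets $e(\Omega)$. For each
 $\varepsilon>0$ it provides finitely many definable families of blocks in
 $e(\Omega)$, such that the rational points of height at most $H$ lie in
 $O(H^\varepsilon)$ of these blocks. A block is a connected definable
 manifold which is locally semi-algebraic. We take
 $\varepsilon=1/(2\kappa)$, with $\kappa$ as in Lemma~\ref{Split}. Let
 $Y\subset P(\bbC)$ be the definable set of points which are mapped into a
 block of positive dimension in one of these families.

 Let $s\in\Xi$ have degree $d$ over $k$. Its conjugates give $\gg d$
 rational points of height $\ll d^\kappa$ in one of the sets $e(\Omega)$.
 These lie in $O(d^{1/2})$ blocks. So if $d$ is large, some conjugate of
 $s$ lies in $Y$. By Northcott's theorem this applies to all but finitely
 many $s\in\Xi$. The Zariski closure of $Y\cap\Xi$ has finitely many
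 conjugates, and they cover almost all of $\Xi$. Hence $Y$ is Zariski
 dense in $P$.

 Decompose $Y$ into analytic cells. One of them is Zariski dense. By
 Baire's theorem it contains a point $s_0$ which lies in no proper closed
 subvariety defined over $\Qbar$. The block through $e(s_0)$ contains an
 analytic semi-algebraic arc starting at $e(s_0)$. Its lift to $\Omega$ is
 analytic, since $e$ is an analytic immersion. Now apply
 Lemma~\ref{Arc}.
\end{proof}
\begin{propn}\label{Induct}
 The family $P$ is linear.
\end{propn}
\begin{proof}
 We use induction on $\dim P$, the case of a point being trivial. Spread
 out the variety $Q$ of Lemma~\ref{Count} over $\Qbar$. We obtain
 $\calQ\subset R\times P$, dominating $P$, such that $\calQ\to R$ is a
 smooth topological fibration with $Q$ as a fibre. Linearity depends only
 on the dimension and the monodromy, so all fibres are linear. Replacing
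 $R$ by a general complete intersection of dimension $\dim P-\dim Q$ and
 shrinking, we may assume that $\calQ\to P$ is \'etale. Replace $P$ by
 $\calQ$ and $\Xi$ by its inverse image, and enlarge $k$. We now have a
 smooth fibration $r:P\to R$ whose fibres are connected, linear and of
 dimension $n>0$.

 The spaces $U(Q)$, for $Q$ a fibre of $r$, form a local system
 $U\subset W_\bbQ$ of rank $2n$ on $P$. Its stalks are sub-Hodge
 structures. The fundamental group of the geometric generic fibre has
 normal image in the arithmetic fundamental group of $P$. So the latter
 group preserves $U\tensor\bbQ_l$, and also $U^\perp\tensor\bbQ_l$. By
 Lemma~\ref{LinAb} applied to the fibres, $F^0U=U_\bbC\cap\ker\theta$ at
 every point of $P$. As in the proof of that lemma, $U$ becomes constant
 on a finite \'etale cover. We pass to this cover and to the Stein
 factorisation of $r$. Then $E_\bbQ/U^\perp$ defines a morphism $a$ from
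 $P$ to an abelian variety $A$ of dimension $n$, and $a$ is \'etale on the
 fibres of $r$. It factors through the Albanese variety of a
 compactification of $P$, so its fibres through points of $P(\Qbar)$ are
 defined over $\Qbar$.

 Fix $s_0\in\Xi$, and let $P_1$ be the connected component of $s_0$ in
 $a^{-1}(a(s_0))$. Enlarge $k$ so that $P_1$ is defined over it. As $P_1$
 is \'etale over $R$, the set $\Xi_1=P_1\cap r^{-1}(r(\Xi))$ is Zariski
 dense in $P_1$, stable under $G_k$ and of bounded height.

 We claim that each $s_1\in\Xi_1$ is split. Consider a flat section of a
 quotient of $E_\bbR$ by $U_\bbR$ or $U^\perp_\bbR$, over a connected
 subvariety defined over $\Qbar$. Suppose that at one algebraic point it is
 rational and has open Galois stabiliser for each $l$. Then it is fixed by
 an open subgroup of the arithmetic fundamental group, so the same holds
 at every algebraic point. Now $e$ is flat modulo $U$ along the fibre of
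 $r$ through $s_1$, and this fibre meets $\Xi$. Also $e$ is flat modulo
 $U^\perp$ along $P_1$, which contains $s_0$. Since $E_\bbQ$ embeds in
 $E_\bbQ/U\oplus E_\bbQ/U^\perp$, the claim follows.

 By induction $P_1$ is linear. Each point near $s_0$ is joined to $P_1$ by
 a short path in a fibre of $r$. So near $s_0$ the map $e$ takes values in
 $e(s_0)+U(P_1)_\bbR+U_\bbR$, and by analytic continuation it does so
 everywhere. Therefore $\dim U(P)\leq2\dim P_1+2n=2\dim P$.
\end{proof}

Now take a component of positive dimension of the Zariski closure in
Theorem~\ref{MainThm}. A dense open subset $P$ of it is a family, defined
over $k$ once $k$ is enlarged. The set of all exceptional members of $P$
is Zariski dense and $G_k$-stable. It has bounded height by
Proposition~\ref{MainProp}, and it consists of split points by
Lemma~\ref{Split}. So $P$ is linear by Proposition~\ref{Induct}, and the
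component is abelian by Lemma~\ref{LinAb}. This proves
Theorem~\ref{MainThm}.

\begin{proof}[Proof of Corollary~\ref{Linear}]
 If the corollary fails, then the linear system is dominated by an
 abelian family. Let $C$ be a general member and $v\neq0$ an invariant
 vector field. The form $\iota_v\omega$ is the residue of a $2$-form on $S$
 with a simple pole along $C$. So its class lies in the span of the
 vanishing cycles. This class is also fixed by a subgroup of finite index
 in the monodromy group, hence by a power of each Picard--Lefschetz
 transformation. Thus it is orthogonal to all vanishing cycles. The
 intersection form is non-degenerate on their span, so $\iota_v\omega=0$
 for all $\omega$. This contradicts \eqref{inj}.
\end{proof}
\begin{proof}[Proof of Corollary~\ref{Finite}]
 Suppose that there are infinitely many exceptional curves of some degree.
 The proof of the theorem gives an abelian family $P$ defined over $\Qbar$,
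 with its morphism $a$ to $A$. Let $\Pbar$ be a smooth compactification,
 and let $J$ be the constant part of the relative Jacobian of $\calC$. The
 map $f^*$ induces a morphism of mixed Hodge structures
 $T\to\HH^1(P,\RR^1\rho_*\bbQ)$, whose target contains
 $\HH^1(\Pbar)\tensor\HH^1(J)$. Let $v_j$ and $\alpha_j$ be dual bases of
 the invariant vector fields and $1$-forms on $A$. The image of a
 holomorphic $2$-form $\omega$ is $\sum a^*\alpha_j\tensor[\iota_{v_j}\omega]$.
 It lies in $\HH^1(\Pbar)\tensor\HH^1(J)$, and it is non-zero if
 $\omega\neq0$. By the Lefschetz $(1,1)$ theorem, $T$ has no non-zero
 summand of type $(1,1)$. So we obtain an embedding
 \[ T\subset\HH^1(\Pbar)\tensor\HH^1(J)\subset\HH^2(A'),\qquad
    A'=\operatorname{Alb}(\Pbar)\times J. \]
 This contradicts (1).

 Over $\bbQ_l$ the embedding is equivariant for an open subgroup of $G_k$.
 Hence the Lie algebra $\mathfrak g$ of the Galois image on
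 $T\tensor\bbQ_l(1)$ is a subquotient of $\End\HH^1(A',\bbQ_l)$, and its
 Hodge--Tate weights lie in $\{-1,0,1\}$. Under (2) we have
 $\mathfrak g=\bigwedge^2(T\tensor\bbQ_l(1))$, which has the weight $2$
 because $p_g(S)\geq2$. This is again a contradiction.
\end{proof}

\end{document}
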